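\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{freethm}{Free Group Theorem}
\newtheorem*{extthm}{Extension Theorem}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\bdy}{\partial}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{Hyperbolic actions and bounded cohomology\\ in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Handel and Mosher showed that the second bounded cohomology of a group contains $\ell^1$ if a finite index normal subgroup has a hyperbolic action satisfying their global WWPD hypothesis. Assuming only that a finite index subgroup has a nonelementary hyperbolic action with two inequivalent loxodromic elements, we prove that bounded cohomology with trivial real coefficients contains $\ell^\infty$ in every degree $n\ge2$. For $n\ge4$, nonvanishing is new even for free groups.
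\end{abstract}

\section{Introduction}

Bestvina and Fujiwara \cite{BF}, building on the counting quasimorphisms of Brooks \cite{Brooks}, proved that $H^2_b(\Gamma;\R)$ is infinite dimensional when $\Gamma$ has a nonelementary hyperbolic action with two \emph{inequivalent} loxodromic elements, meaning two whose oriented quasi-axes cannot be translated so as to fellow travel for arbitrarily long distances. In applications it is often only a finite index subgroup that acts. For this situation Handel and Mosher \cite{HM} proved the Global WWPD Theorem, which embeds $\ell^1$ in $H^2_b(\Gamma;\R)$. It requires a Schottky subgroup all of whose nontrivial elements have the WWPD property of \cite{BBF}, together with a similar condition on each twist of the action by an inner automorphism of $\Gamma$.

Much less is known in higher degrees. Let $F$ be the free group of rank~2. Soma \cite{Soma1,Soma2} used hyperbolic 3-manifolds to prove that $H^3_b(F;\R)$ is infinite dimensional and that its seminorm is not a norm. Both facts were extended to acylindrically hyperbolic groups in \cite{FPS,FFPS}. Whether $H^n_b(F;\R)$ vanishes for $n\ge4$ has been a long standing problem, and the natural candidates for nonzero classes, cup products of Brooks classes, are zero \cite{BM1,Heuer}. For recent accounts of the problem, for free groups and for surface groups, see \cite{Bran,BuFr}.

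In this paper we remove all WWPD assumptions from the theorem of Handel and Mosher, and we obtain the conclusion in every degree $n\ge2$. Our only assumption is the following.

\begin{description}
\item[Virtual Bestvina--Fujiwara Hypothesis:] Some finite index subgroup of $\Gamma$ has a hyperbolic action which possesses an independent pair of loxodromic elements and an inequivalent pair of loxodromic elements.
\end{description}

\begin{mainthm}
If $\Gamma$ satisfies the virtual Bestvina--Fujiwara hypothesis, then for every $n\ge2$ there is a linear embedding $\ell^\infty\to H^n_b(\Gamma;\R)$ which is bi-Lipschitz for the canonical seminorm and whose image consists of exact classes. For every $n\ge3$, the classes of seminorm zero form a subspace of $H^n_b(\Gamma;\R)$ of dimension at least $2^{\aleph_0}$.
\end{mainthm}

A nonelementary action with a single WWPD element has an inequivalent pair \cite[Proposition 2.9]{HM}, so the Global WWPD Theorem is contained in the case $n=2$. The Main Theorem is the combination of two results with independent proofs.

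\begin{freethm}
For every $n\ge2$ there is a linear map $\xi\mapsto c_\xi$ from $\ell^\infty$ to the bounded $n$-cocycles of $F$ such that
$$\limsup_{m}|\xi_m|\;\le\;\bigl\|[c_\xi]\bigr\|\;\le\; n(n+1)\sup_m|\xi_m|.$$
For $n\ge3$, the classes of seminorm zero form a subspace of $H^n_b(F;\R)$ of dimension $2^{\aleph_0}$.
\end{freethm}

\begin{extthm}
If $\Gamma$ satisfies the virtual Bestvina--Fujiwara hypothesis, then there is an injective homomorphism $\phi\colon F\to\Gamma$ such that for every $n\ge2$ the map $\phi^*\colon H^n_b(\Gamma;\R)\to H^n_b(F;\R)$ has a bounded linear right inverse with values in the exact classes.
\end{extthm}

The cocycles $c_\xi$, constructed in Section~\ref{SecFree}, are explicit higher dimensional analogues of Brooks' counting functions. Their boundedness rests on a packing lemma, proved with the stepping-up device of Erd\H os and Hajnal from Ramsey theory \cite{EHR}. The closest precedents for the Extension Theorem are the theorems of Hull--Osin \cite{HO} and Frigerio--Pozzetti--Sisto \cite{FPS}, which extend exact classes from hyperbolically embedded subgroups. Such subgroups need not exist in our setting, and Sections~\ref{SecLox} and~\ref{SecExt} develop a different method.

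\begin{corollary}
The conclusions of the Main Theorem hold for:
\begin{enumerate}
\item every group with a finite index subgroup that has a nonelementary hyperbolic action with a WWPD element, in particular every acylindrically hyperbolic group;
\item every subgroup of the mapping class group of a finite type orientable surface that is not virtually abelian;
\item every finitely generated subgroup of $\mathsf{Out}(F_r)$ that is not virtually abelian;
\item the discrete group $\mathrm{Diff}_0(S)$, for $S$ a closed oriented surface of genus~$\ge2$.
\end{enumerate}
\end{corollary}

For (1) see the comment above and \cite{Osin}. The proofs that the groups in (2) and (3) have infinite dimensional $H^2_b$, in \cite{BF} and in \cite{HM1,HM2} respectively, produce a nonelementary action with a WWPD element for a quotient of a finite index subgroup. Such an action pulls back by \cite[Corollary 2.5]{HM}. For (4), the hypothesis is verified in \cite[Section 5]{BHW}.

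\paragraph{Remark.} The inequivalent pair cannot be omitted from the hypothesis: an irreducible cocompact lattice in $\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\R)$ acts nonelementarily on the hyperbolic plane, but has no nonzero exact class in degree~2 \cite{BuMo}. Nor can ``finite index'' be weakened to ``normal with cyclic quotient'': the base of $F\wr\Z$ maps onto $F$, but $H^n_b(F\wr\Z;\R)=0$ for all $n\ge1$ \cite{Monod}.

\section{Counting cocycles on a free group}\label{SecFree}

Section~\ref{SecBasic} fixes notation. Section~\ref{SecBoxes} contains the packing lemma, and Section~\ref{SecCocycles} uses it to prove the Free Group Theorem.

\subsection{Basic concepts}\label{SecBasic}

For a group $G$, let $C_n(G)$ be the real vector space with basis $G^{n+1}$, with the $\ell^1$ norm and the boundary $\bdy=\sum_j(-1)^j\bdy_j$, where $\bdy_j$ omits the $j^{\text{th}}$ entry. An \emph{$n$-cochain} is a function $c\colon G^{n+1}\to\R$ that is invariant under the diagonal left action of $G$. We extend it linearly to $C_n(G)$; its coboundary is $c\circ\bdy$. The bounded cochains form a complex with cohomology $H^*_b(G;\R)$, and the seminorm of a class is the infimum of the supremum norms of its representatives. A class is \emph{exact} if it is represented by the coboundary of a possibly unbounded cochain. For $F=\langle a,b\rangle$ every class of degree $\ge2$ is exact. We write $T$ for the Cayley tree of $F$.

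\subsection{Disjoint boxes}\label{SecBoxes}

A \emph{$k$-box} is a subset $J_1\times\dots\times J_k$ of $\Z^k$, where the $J_i$ are nonempty finite intervals which are consecutive, meaning that $\min J_{i+1}=\max J_i+1$. Let $\pi_j\colon\Z^k\to\Z^{k-1}$ forget the $j^{\text{th}}$ coordinate.

\begin{lemma}\label{LemBoxes}
For all $k,m\ge1$ there are a finite family $\B$ of pairwise disjoint $k$-boxes and a nonempty subset $P$ of their union such that:
\begin{enumerate}
\item two points of $P$ which differ in exactly one coordinate lie in different boxes;
\item $|\pi_j(P)|\le|P|/m$ for $j=1,\dots,k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=1$ take $m$ points, each forming its own box. Suppose that $(\B,P)$ works for the parameters $k$ and $2^km$. After a diagonal translation, all of its boxes lie in $[0,h)^k$ for some integer $h$. We construct $(\B',P')$ for $k+1$ and $m$ inside $[0,2^h)^{k+1}$, numbering the coordinates from $0$ to $k$. For distinct integers $x,y\in[0,2^h)$, let $\Delta(x,y)\in[0,h)$ be the highest position in which their binary expansions differ.

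\emph{The boxes.} Let $H=H_1\times\dots\times H_k\in\B$, let $e=\min H_1$, and let $J_0\subset[0,2^h)$ be a dyadic interval of length $2^e$, that is, a set obtained by prescribing all digits in positions $\ge e$. For $x\in J_0$ and $y>\max J_0$, the number $\Delta(x,y)$ is independent of $x$, is at least $e$, and is nondecreasing in $y$. Put
$$J_i=\{y:\ \max J_0<y<2^h,\ \Delta(x,y)\in H_i\},\qquad 1\le i\le k.$$
If these sets are all nonempty, then $J_0\times\dots\times J_k$ is a $(k+1)$-box, and we include it in $\B'$. A point $(y_0,\dots,y_k)$ of this box determines $H$, because $(\Delta(y_0,y_i))_{i=1}^k\in H$. It therefore determines $e$, and then $J_0$. So the boxes of $\B'$ are pairwise disjoint.

\emph{The points.} Let $p=(p_1,\dots,p_k)\in P$, so that $p_1<\dots<p_k$, and let $x_0\in[0,2^h)$ have the digit $0$ in each position $p_i$. Put $x_1=x_0+2^{p_1}$. For $i\ge2$, obtain $x_i$ from $x_0$ by changing the digit in position $p_i$ to $1$ and all lower digits to $0$. Let $P'$ be the set of all resulting points $(x_0,\dots,x_k)$. We have $x_i>x_0$ and $\Delta(x_0,x_i)=p_i$ for $i\ge1$. Hence $|P'|=2^{h-k}|P|$, and $(x_0,\dots,x_k)$ lies in the box built from the $H$ containing $p$ and the $J_0$ containing $x_0$. Note also that for $i\ge2$ we have $\Delta(x_1,x_i)=p_i$, and that $x_i$ is determined by $x_1$ and $p_i$.

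Suppose that two points of $P'$ differ only in coordinate $j$. If $j\ge1$, the corresponding points of $P$ differ in coordinate $j$ and in no other. If $j=0$, they differ in coordinate $1$ and in no other. In both cases they lie in different boxes of $\B$, and (1) follows for $P'$.

For $j\ge1$, the coordinates other than $x_j$ are determined by $x_0$ and $\pi_j(p)$. The coordinates other than $x_0$ are determined by $x_1$ and $\pi_1(p)$. Each projection of $P'$ therefore has at most $2^h|P|/(2^km)=|P'|/m$ points, which is~(2).
\end{proof}

\subsection{The cocycles}\label{SecCocycles}

Fix $n\ge2$ and put $k=n-1$. For each $m\ge1$ take $(\B_m,P_m)$ from Lemma~\ref{LemBoxes}. After diagonal translations, the boxes of $\B_m$ lie in $I_m^k$, where $I_1,I_2,\dots$ are pairwise disjoint finite intervals of positive integers. Then all boxes in $\bigcup_m\B_m$ are pairwise disjoint.

Given an interval $I=[u,v]$ of positive integers and signs $s_i=\pm1$, consider the reduced word
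$$w_I(s)=b^{s_{u-1}}\,a^{u}\,b^{s_u}\,a^{u+1}\,b^{s_{u+1}}\cdots a^{v}\,b^{s_v}.$$
The \emph{cuts} of a box $B=J_1\times\dots\times J_k$ are the $n$ integers $q_0=\min J_1-1$ and $q_i=\max J_i$, $1\le i\le k$. They determine $B$. Put
$$\varepsilon_B(s)=s_{q_0}s_{q_1}\cdots s_{q_k}.$$
A \emph{copy} of $B$ is an oriented segment $Y\subset T$ labelled by $w_{J_1\cup\dots\cup J_k}(s)$ for some $s$, and its \emph{sign} is $\varepsilon(Y)=\varepsilon_B(s)$. Deleting the $n$ open edges of $Y$ that correspond to the letters $b^{s_{q_0}},\dots,b^{s_{q_k}}$ cuts $T$ into $n+1$ components. Color them $0,\dots,n$ in their order along $Y$, obtaining a map $\chi_Y\colon F\to\{0,\dots,n\}$. The vertices of $Y$ of color $i\in[1,k]$ are those on the syllables $a^p$ with $p\in J_i$. Define
$$\omega_Y(y_0,\dots,y_n)=\sgn\bigl(\chi_Y(y_0),\dots,\chi_Y(y_n)\bigr),$$
where $\sgn$ is the sign of a permutation of $\{0,\dots,n\}$ and is zero on tuples with a repeated entry. Then $\omega_Y\circ\bdy=0$, because $\sgn\circ\,\bdy$ is an alternating function of $n+2$ variables on a set with $n+1$ elements.

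\begin{lemma}\label{LemCount}
For each $\bar y\in F^{n+1}$ there are at most $n(n+1)$ copies $Y$ of boxes of $\bigcup_m\B_m$ such that $\omega_Y(\bar y)\ne0$.
\end{lemma}

\begin{proof}
If $\omega_Y(\bar y)\ne0$ then $\bar y$ has one entry of each color. It suffices to show that $Y$ is determined once we know the entries $y,y'$ of colors $0$ and $n$. The copy $Y$ is an oriented subsegment of $[y,y']$. The entry of color $i\in[1,k]$ has its closest point on $[y,y']$ in a syllable $a^{p_i}$ of $Y$ with $p_i\in J_i$, and this syllable is a maximal run of $a$-edges in $[y,y']$. So the $k$ runs are determined by $\bar y,y,y'$, and their lengths, in increasing order, form a point $(p_1,\dots,p_k)$ of the box of $Y$. By disjointness this determines the box. The position of the first run then determines $Y$.
\end{proof}

For $\xi\in\ell^\infty$ we may therefore define
$$c_\xi=\sum_{m\ge1}\xi_m\sum_{B\in\B_m}\ \sum_{\text{copies $Y$ of }B}\varepsilon(Y)\,\omega_Y .$$
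This sum is pointwise finite and $F$-invariant. So $c_\xi$ is a cocycle, and $\|c_\xi\|_\infty\le n(n+1)\|\xi\|_\infty$.

To detect its class we use chains whose boundaries are small modulo the action of $F$, in the spirit of \cite{MM}.

\begin{lemma}\label{LemTest}
For each $m$ there is a chain $z_m\in C_n(F)$ such that $\|z_m\|_1\le1$, $c_\xi(z_m)=\xi_m$ for all $\xi$, and
$$|\beta(\bdy z_m)|\le k\,\|\beta\|_\infty/\sqrt m$$
for every bounded $(n-1)$-cochain $\beta$.
\end{lemma}

\begin{proof}
Let $\E_s$ denote the average over all choices of the signs in $w_{I_m}(s)$. For $p\in P_m$ let $B(p)$ be the box containing $p$, and let
$$\sigma(p,s)=(y_0,\dots,y_n),$$
where $y_0=1$, where $y_n=w_{I_m}(s)$, and where for $1\le j\le k$ the element $y_j$ is the prefix of $w_{I_m}(s)$ that ends just before the syllable $a^{p_j}$. Put
$$z_m=\frac1{|P_m|}\sum_{p\in P_m}\E_s\bigl[\varepsilon_{B(p)}(s)\,\sigma(p,s)\bigr].$$
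Clearly $\|z_m\|_1\le1$.

A copy $Y$ with $\omega_Y(\sigma(p,s))\ne0$ lies in $[y_0,y_n]$. It is oriented from $y_0$ to $y_n$, since all exponents of $a$ are positive, and so $y_j$ has color $j$. By the proof of Lemma~\ref{LemCount}, $Y$ is the evident copy of $B(p)$ in $w_{I_m}(s)$, and for this copy $\omega_Y(\sigma(p,s))=1$. Thus $c_\xi(\sigma(p,s))=\xi_m\varepsilon_{B(p)}(s)$, and $c_\xi(z_m)=\xi_m$.

Next consider the faces. By invariance, $\beta(\bdy_0\sigma(p,s))$ depends only on $p$ and on the signs $s_i$ with $i\ge p_1$. The product $\varepsilon_{B(p)}(s)$ has a factor $s_{q_0}$ with $q_0<p_1$, and averaging over this sign gives $\beta(\bdy_0z_m)=0$. Similarly $\bdy_n\sigma(p,s)$ involves only the signs $s_i$ with $i<p_k$, whereas $q_k\ge p_k$. So $\beta(\bdy_nz_m)=0$.

For $1\le j\le k$, the face $\bdy_j\sigma(p,s)$ depends only on $s$ and $\pi_j(p)$. Let $\Lambda$ range over the nonempty fibers of $\pi_j$ in $P_m$. By Lemma~\ref{LemBoxes}(1), the functions $\varepsilon_{B(p)}$, $p\in\Lambda$, are distinct monomials in the signs, and hence are orthonormal. Using the Cauchy--Schwarz inequality twice and then Lemma~\ref{LemBoxes}(2),
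\begin{align*}
|\beta(\bdy_jz_m)|&\le\frac{\|\beta\|_\infty}{|P_m|}\sum_\Lambda\E_s\Bigl|\sum_{p\in\Lambda}\varepsilon_{B(p)}(s)\Bigr|
\le\frac{\|\beta\|_\infty}{|P_m|}\sum_\Lambda\sqrt{|\Lambda|}\\
&\le\frac{\|\beta\|_\infty}{|P_m|}\sqrt{|\pi_j(P_m)|\,|P_m|}\le\frac{\|\beta\|_\infty}{\sqrt m}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of the Free Group Theorem]
Evaluating on $z_m$ gives, for every bounded $(n-1)$-cochain $\beta$,
\begin{equation}\label{EqLower}
\|c_\xi+\beta\circ\bdy\|_\infty\ge|\xi_m|-k\|\beta\|_\infty/\sqrt m .
\end{equation}
Hence $\|[c_\xi]\|\ge\limsup|\xi_m|$. The upper bound has already been proved.

Now let $n\ge3$. We have $\omega_Y=\eta_Y\circ\bdy$, where
$$\eta_Y(y_0,\dots,y_{n-1})=\sgn\bigl(1,\chi_Y(y_0),\dots,\chi_Y(y_{n-1})\bigr).$$
If $\eta_Y(\bar y)\ne0$ then $\bar y$ has entries of colors $0$, $2$ and $n$. Since $2\le k$, these three entries locate one syllable of $Y$, as in Lemma~\ref{LemCount}, so together with the box they determine $Y$. The sum of $\varepsilon(Y)\eta_Y$ over the copies of a single box is therefore a bounded cochain. It follows that $[c_\xi]=0$ when $\xi$ has finite support, and hence that $\|[c_\xi]\|=0$ when $\xi_m\to0$. On the other hand, \eqref{EqLower} shows that $[c_\xi]\ne0$ when $\sqrt m\,\xi_m$ is unbounded. The sequences $\xi_m=m^{-\alpha}$, $0<\alpha<1/2$, thus give $2^{\aleph_0}$ linearly independent classes of seminorm zero. There cannot be more, since $F$ is countable.
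\end{proof}

\section{Inequivalent loxodromic elements}\label{SecLox}

After reviewing hyperbolic actions in Section~\ref{SecHyp}, we find in Section~\ref{SecSix} six elements which remain loxodromic and inequivalent under all twists of a given action.

\subsection{Hyperbolic actions}\label{SecHyp}

A \emph{hyperbolic action} is an isometric action on a geodesic metric space $X$ whose Gromov products satisfy
$$(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$$
for some $\delta\ge0$. Fix a base point $o\in X$. We use the Morse lemma and the local-to-global principle for quasigeodesics freely; see \cite[Chapter III.H]{BH}. A loxodromic element $g$ has an ordered pair of fixed points $\bdy_\pm g=(\bdy_-g,\bdy_+g)$ in $\bdy X$, and an oriented quasi-axis through the points $g^io$. Two loxodromic elements are \emph{independent} if they have no fixed point in common, and an action with such a pair is \emph{nonelementary}.

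Following \cite{BF}, loxodromic elements $g,h$ are \emph{equivalent}, written $g\sim h$, if there is a constant $R$ such that every segment of the quasi-axis of $g$ has a translate within Hausdorff distance $R$ of a segment of the quasi-axis of $h$, with initial endpoints $R$-close and terminal endpoints $R$-close. This relation is unaffected by taking positive powers or by inverting both elements. Let $\Omega(g)$ be the closure of the orbit of $\bdy_\pm g$ in the space of ordered pairs of distinct points of $\bdy X$. By \cite[Lemma 2.8]{HM} and the remark following it,
\begin{equation}\label{EqOmega}
g\sim h\iff\Omega(g)=\Omega(h)\iff\Omega(g)\cap\Omega(h)\ne\emptyset,
\end{equation}
and $\bdy_+g=\bdy_+h$ implies $g\sim h$.

From now on $\Gamma$ satisfies the virtual Bestvina--Fujiwara hypothesis. Passing to the normal core of the given subgroup, and to powers of the given elements, we obtain a finite index normal subgroup $N\triangleleft\Gamma$ with a nonelementary hyperbolic action on $X$ and loxodromic elements $g\not\sim h$. The relation $\sim$ always refers to this action. Choose coset representatives $\gamma_1=1,\dots,\gamma_K$ of $N$ in $\Gamma$, and for $w\in N$ put
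$$i_\kappa(w)=\gamma_\kappa w\gamma_\kappa^{-1},\qquad|w|_\kappa=d(o,i_\kappa(w)o).$$

\subsection{Six elements}\label{SecSix}

The first lemma concatenates elements without cancellation in all $K$ twisted actions at once. For related results on simultaneous actions see \cite{CW}.

\begin{lemma}\label{LemConcat}
There are a finite set $\Sigma\subset N$ and a constant $C$ such that for all $w,w'\in N$ some $s\in\Sigma$ satisfies $|wsw'|_\kappa\ge|w|_\kappa+|w'|_\kappa-C$ for all $\kappa$.
\end{lemma}

\begin{proof}
It suffices to find $\Sigma$ and $C$ for which $s\in\Sigma$ can always be chosen with $(i_\kappa(w)^{-1}o\,|\,i_\kappa(sw')o)_o\le C$ for all $\kappa$. If there are none, choose a counterexample $(w_\alpha,w'_\alpha)$ for each pair $\alpha=(\Sigma,C)$. These pairs form a directed set; fix an ultrafilter containing its tails. For families $x=(x_\alpha)$ and $y=(y_\alpha)$ of points of $X$, write $x\approx y$ if $(x_\alpha|y_\alpha)_o\to\infty$ along the ultrafilter. This relation is symmetric, transitive and $N$-invariant.

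Put $x^\kappa=(i_\kappa(w_\alpha)^{-1}o)$ and $y^\kappa=(i_\kappa(w'_\alpha)o)$. The $K$ sets $\{s:x^\kappa\approx i_\kappa(s)y^\kappa\}$ cover $N$. Each nonempty one is a left coset of the subgroup $N_\kappa=\{s:y^\kappa\approx i_\kappa(s)y^\kappa\}$. If a group is covered by finitely many cosets of subgroups, then one of the subgroups has finite index \cite{Neumann}. So some $i_\kappa(N_\kappa)$ contains arbitrarily high powers of the two members of an independent pair. It therefore contains $f_1,f_2$ such that, for some $C'$, the four points $f_i^{\pm1}o$ have pairwise Gromov products $\le C'$ at $o$ and have distance $>2C'+3\delta$ from $o$.

Given $y\in X$, at most one of the four points has product $>C'+\delta$ with $y$. So some $f\in\{f_1,f_2\}$ satisfies $(y|f^{\pm1}o)_o\le C'+\delta$ for both signs. Then
$$(fy|fo)_o=d(o,fo)-(y|f^{-1}o)_o>C'+2\delta,$$
and hyperbolicity forces $(y|fy)_o\le C'+2\delta$. This contradicts $y^\kappa\approx f_1y^\kappa$ and $y^\kappa\approx f_2y^\kappa$.
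\end{proof}

\begin{lemma}\label{LemSix}
There are $u_1,\dots,u_6\in N$ such that the sets
$$U_j=\{i_\kappa(u_j)^{\pm1}:1\le\kappa\le K\}$$
consist of loxodromic elements, and no element of $U_j$ is equivalent to an element of $U_{j'}$ when $j\ne j'$.
\end{lemma}

\begin{proof}
For $r\ge1$, list the elements $i_\kappa^{-1}(g^r)$ and $i_\kappa^{-1}(h^r)$, $1\le\kappa\le K$, as $w_1,\dots,w_{2K}$. Apply Lemma~\ref{LemConcat} repeatedly to form $w=w_1s_1\cdots s_{2K-1}w_{2K}$, and once more to the pair $(w,w)$ to obtain $s_{2K}$. The element $v_r=ws_{2K}$ satisfies
$$|v_r^2|_\kappa\ge2\sum_{i=1}^{2K}\bigl(|w_i|_\kappa+|s_i|_\kappa\bigr)-C'$$
for all $\kappa$, with $C'$ independent of $r$.

Fix $\kappa$, and consider the $i_\kappa(v_r)$-periodic broken geodesic through the images of $o$ under the successive prefixes of $i_\kappa(w_1)i_\kappa(s_1)\cdots i_\kappa(s_{2K})$. Any two consecutive periods form a $(1,C')$-quasigeodesic, and the length of a period tends to infinity with $r$. So for large $r$ this path is a quasigeodesic with constants independent of $r$, and $i_\kappa(v_r)$ is loxodromic. One translate of the path passes through $g^{-\lfloor r/2\rfloor}o$ and then $g^{\lceil r/2\rceil}o$, and another does the same for $h$. Hence the sets $\Omega(i_\kappa(v_r))$ contain a sequence converging to $\bdy_\pm g$ and a sequence converging to $\bdy_\pm h$ as $r\to\infty$.

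If infinitely many of the $i_\kappa(v_r)$ were equivalent, their common set $\Omega$ would contain both $\bdy_\pm g$ and $\bdy_\pm h$, and \eqref{EqOmega} would give $g\sim h$. So each equivalence class contains $i_\kappa(v_r)^{\pm1}$ for only finitely many $r$. We can therefore choose $u_j=v_{r_j}$ inductively.
\end{proof}

Put $U=\bigcup_jU_j$, and say that the elements of $U_j$ have \emph{type} $j$. If $u,u'\in U$ have different types then $\bdy_-u\ne\bdy_+u'$, since $u^{-1}\not\sim u'$. So the sequence $\dots,u^{-2}o,u^{-1}o,o,u'o,u'^2o,\dots$ is a quasigeodesic. There are finitely many such pairs, and the local-to-global principle gives constants $M_0$ and $C_0\ge1$ with the following property.

\begin{description}
\item[Syllable Property:] Let $M\ge M_0$, and consider a word in the alphabet $U$ which is a product of $M^{\text{th}}$ powers of letters, consecutive powers having different types. Let $o=z_0,z_1,z_2,\dots$ be the images of $o$ under its successive prefixes. Then $(z_i|z_l)_{z_j}\le C_0$ and $d(z_i,z_l)\ge(l-i)/C_0-C_0$ whenever $i\le j\le l$.
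\end{description}

\section{The Extension Theorem}\label{SecExt}

The plan is to read an element of $F$ along each geodesic of $X$, by recording where the geodesic follows a quasi-axis of each of the six types, and to pull cochains back by this reading. For maps between free groups, similar readings appear in \cite{HS}.

The difficulty is that ``follows'' requires a threshold, and two geodesics which fellow travel may fall on opposite sides of that threshold at arbitrarily many places. We choose the threshold at random, so that the probability of a disagreement decays exponentially with the distance from the places where the geodesics separate. Averaging to obtain exponential decay is an idea of Mineyev \cite{Mineyev}, who used it for hyperbolic groups. We then construct a chain map by the method of acyclic models, using chains supported on segments and projections to subsegments, as Bucher and Monod do for trees \cite{BM2}.

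The letter $A$ denotes constants, not always the same. They may depend on the action, on the choices made in Section~\ref{SecLox} and Step~1, on a degree or exponent, and on the cardinality of a finite set $S\subset X$. They never depend otherwise on $S$, or on the threshold $t$.

\paragraph{Step 1: Markers.}
A \emph{line} is an ordered pair $\ell=(x,y)$ of points of $X$. The \emph{height} of $z\in X$ on $\ell$ is $\hgt_\ell(z)=(y|z)_x\in[0,d(x,y)]$. Expanding the products gives
\begin{equation}\label{EqHeight}
\hgt_\ell(z)-\hgt_\ell(p)=(y|z)_p-(x|z)_p .
\end{equation}
A pair $(p,q)$ is \emph{$C$-aligned} with $\ell$ if $(x|y)_p\le C$ and $(p|y)_q\le C$. In that case $d(x,p)+d(p,q)+d(q,y)\le d(x,y)+4C$. So $p$ and $q$ are at a distance bounded in terms of $C,\delta$ from the points of the same heights on a geodesic $[x,y]$. Also $(x|q)_p\le2C$, and
\begin{equation}\label{EqAligned}
(q|y)_p\ge d(p,q)-C,\qquad\hgt_\ell(q)-\hgt_\ell(p)\ge d(p,q)-3C .
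\end{equation}
The \emph{shadow} of the pair is the interval $[\hgt_\ell(p),\hgt_\ell(q)]$.

Choose $\epsilon>0$ with $e^{2\epsilon\delta}\le2$, and put
$$\tau=\tfrac14e^{-\epsilon C_0},\qquad C_1=C_0+\epsilon^{-1}\log4,\qquad D=C_1+3\delta+1 .$$
A pair $(wo,wu^io)$ with $w\in N$, $u\in U_j$ and $i\ge1$ is a \emph{segment of type $j$}. There is a constant $O>0$ such that:
\begin{description}
\item[Overlap Property:] If two segments of different types are $C_1$-aligned with the same line, then their shadows intersect in length at most $O$.
\end{description}
Indeed, by the Morse lemma the two corresponding pieces of quasi-axes fellow travel the part of $[x,y]$ over the intersection, with uniform constants and in the same direction. Unbounded intersections would give $u\sim u'$ for some $u,u'\in U$ of different types.

Fix $L$ so that $d(o,u^io)>3C_1+2O+D$ for all $u\in U$ and $i\ge L$. A \emph{marker} is a segment $v=(p,q)=(wo,wu^Lo)$, recorded together with its type. Its height on $\ell$ is defined to be $\hgt_\ell(p)$.

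For $p\in X$, let $\rho_p(x,y)$ be the infimum of $\sum_{i=1}^re^{-\epsilon(x_{i-1}|x_i)_p}$ over all sequences $x=x_0,\dots,x_r=y$ with $r\ge1$. This function is symmetric, satisfies the triangle inequality, and satisfies
\begin{equation}\label{EqVisual}
\tfrac12e^{-\epsilon(x|y)_p}\le\rho_p(x,y)\le e^{-\epsilon(x|y)_p}.
\end{equation}
The lower bound is the usual induction for visual metrics: split the sequence at a link such that the parts before and after it each carry at most half of the sum, and apply hyperbolicity twice.

For a marker $v=(p,q)$ and a line $\ell=(x,y)$, put
$$\theta_v(\ell)=\min\{\rho_p(x,y),\,\rho_q(p,y)\}.$$
Given a \emph{threshold} $t\in[\tau,2\tau)$, we say that $v$ is \emph{active} for $\ell$ if $\theta_v(\ell)>t$. This notion is $N$-invariant. By \eqref{EqVisual}, a $C_0$-aligned marker is active, and an active marker is $C_1$-aligned. By \eqref{EqAligned}, an active marker has a shadow of length $>2O+D$ and satisfies $(q|y)_p>D$.

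Let $S\subset X$ be finite and let $\ell\in S\times S$. The \emph{$\ell$-depth} of a marker is the distance from its height to the set $\hgt_\ell(S)$. A marker of positive $\ell$-depth determines a partition $S=S^-\sqcup S^+$ into the points of smaller and of larger height.

\begin{lemma}\label{LemMarkers}
Fix a threshold $t$.
\begin{enumerate}
\item If markers of different types are active for $\ell$, their heights differ by more than $D$.
\item If two markers of different types are active for both $\ell$ and $\ell'$, their heights are in the same order on both lines.
\item Let $v$ be active for $\ell\in S\times S$, with $\ell$-depth $r\ge D$ and partition $S^\pm$. Then $v$ is not active for any line of $S\times S$ outside $S^-\times S^+$. For $\ell'\in S^-\times S^+$, it has $\ell'$-depth $>r-D$ with the same partition, and
$$|\theta_v(\ell)-\theta_v(\ell')|\le A_0e^{-\epsilon r},$$
where $A_0=2\max_{u\in U}e^{\epsilon d(o,u^Lo)}$.
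\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=(x,y)$, $\ell'=(x',y')$ and $v=(p,q)$. Item (1) follows from the Overlap Property and the length of the shadows.

For (2), suppose that $(p',q')$ is higher than $v$ on $\ell$ and lower than $v$ on $\ell'$. By (1) and \eqref{EqHeight}, $(y|p')_p>D$ and $(x'|p')_p>D$. So consecutive terms of the sequence $x',p',y,q,y'$ have products $>D$ at $p$. Hence $(x'|y')_p>D-3\delta>C_1$, contradicting that $v$ is active for $\ell'$.

For (3), equation \eqref{EqHeight} gives $(x|z)_p\ge r$ for $z\in S^-$ and $(y|z)_p\ge r$ for $z\in S^+$. Since $(x|y)_p\le C_1$, it follows that
\begin{align*}
(z|z')_p&\ge r-\delta>C_1&&\text{if $z,z'$ lie in the same part,}\\
(z|z')_p&\le C_1+2\delta&&\text{if they lie in different parts.}
\end{align*}
So $v$ is not active for a line with both ends in one part. If it were active for $(x',y')\in S^+\times S^-$, the sequence $x',y,q,y'$ would give $(x'|y')_p\ge D-2\delta>C_1$, which is impossible.

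Now let $\ell'\in S^-\times S^+$. The assertion about the $\ell'$-depth follows from \eqref{EqHeight} and the two displayed inequalities. Finally,
\begin{align*}
|\rho_p(x,y)-\rho_p(x',y')|&\le\rho_p(x,x')+\rho_p(y,y')\le2e^{-\epsilon r},\\
|\rho_q(p,y)-\rho_q(p,y')|&\le\rho_q(y,y')\le e^{-\epsilon(r-d(p,q))}.\qedhere
\end{align*}
\end{proof}

\paragraph{Step 2: Words.}
Fix $t$. Two markers active for $\ell$ belong to the same \emph{block} of $\ell$ if they have the same type and no active marker of another type has height between theirs. By Lemma~\ref{LemMarkers}(1) the blocks of $\ell$ are linearly ordered by height, and are more than $D\ge1$ apart. So there are at most $d(x,y)+1$ of them. Consecutive blocks have different types.

Let $S\subset X$ be finite. On the disjoint union of the sets of blocks of the lines $\ell\in S\times S$, consider the equivalence relation generated by having a marker in common. Its classes are the \emph{letters} of $S$, and each letter has a type. The sequence of blocks of $\ell$ spells a word $w(\ell)$ in these letters.

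A letter $\alpha$ is \emph{regular} if there are a partition $S=S^-\sqcup S^+$ and letters $\alpha_-,\alpha_+$ with the following properties:
\begin{itemize}
\item if $\ell\notin S^-\times S^+$, then $\alpha$ does not occur in $w(\ell)$;
\item if $\ell\in S^-\times S^+$, then $\alpha$ occurs exactly once in $w(\ell)$, immediately after $\alpha_-$ and immediately before $\alpha_+$.
\end{itemize}
Let $\nu(S,t)$ be one more than the total number of occurrences of irregular letters in the words $w(\ell)$, $\ell\in S\times S$.

\begin{lemma}\label{LemTail}
For $R\ge D+1$ there is a measurable set $Z_R\subset[\tau,2\tau)$, of measure at most $Ae^{-\epsilon R}$, such that $\nu(S,t)\le AR$ for $t\notin Z_R$.
\end{lemma}

\begin{proof}
Consider a line $\ell\in S\times S$ and an interval $[i,i+1]$, $i\in\Z$, at distance $r\ge R-1$ from $\hgt_\ell(S)$. All markers with height in this interval determine the same partition $S^\pm$. Let $\theta^*$ be the supremum of $\theta_v(\ell)$ over these markers, or $0$ if there are none. Suppose that
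$$t\notin[\theta^*-A_0e^{-\epsilon r},\,\theta^*).$$
Then either none of these markers is active for $\ell$, or one of them satisfies $\theta_v(\ell)>t+A_0e^{-\epsilon r}$. By Lemma~\ref{LemMarkers}(3), such a marker is active for precisely the lines of $S^-\times S^+$.

Let $Z_R$ be the union of the excluded sets of thresholds, over all such $\ell$ and $i$. Summing geometric series bounds its measure by $Ae^{-\epsilon R}$. Fix $t\notin Z_R$. We have shown:
\begin{itemize}
\item[$(*)$] If $v$ is active for $\ell$, with $\ell$-depth $\ge R$ and partition $S^\pm$, then the block of $\ell$ containing $v$ contains a marker which is active for precisely the lines of $S^-\times S^+$.
\end{itemize}
(The new marker lies in the block of $v$ because their heights differ by at most $1\le D$.)

Let $B_-,B,B_+$ be consecutive blocks of $\ell$ such that the convex hull of their heights is at distance $\ge R+D$ from $\hgt_\ell(S)$. For all but at most $AR$ blocks $B$ of $\ell$ this situation holds, because blocks are more than $1$ apart. So it suffices to prove that the letter of $B$ is regular.

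The markers of the three blocks all determine the same partition $S^\pm$. By $(*)$, choose $v_-\in B_-$, $v\in B$ and $v_+\in B_+$ which are active for all lines of $S^-\times S^+$. Let $\ell'$ be such a line. By Lemma~\ref{LemMarkers}(2), the markers $v_-,v,v_+$ occur in this order on $\ell'$. By Lemma~\ref{LemMarkers}(3), they have $\ell'$-depth $\ge R$ with partition $S^\pm$. The same is then true of every marker whose height on $\ell'$ lies between those of $v_-$ and $v_+$.

We claim that the blocks of $\ell'$ containing $v_-,v,v_+$ are consecutive. In each other block of $\ell'$ between $v_-$ and $v_+$, use $(*)$ to choose a marker which is also active for $\ell$. Together with $v_-,v,v_+$, these form a sequence of markers active for both lines, in which consecutive terms have different types. By Lemma~\ref{LemMarkers}(2) they occur in the same order on $\ell$, and so they lie in distinct blocks of $\ell$ from $B_-$ to $B_+$. There are only three such blocks, which proves the claim.

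Let $B(\ell')$ be the block of $\ell'$ containing $v$. Suppose that a marker $v'\in B(\ell')$ is active for $\ell''\in S\times S$. Its $\ell'$-depth is at least $R$, so $\ell''\in S^-\times S^+$ by Lemma~\ref{LemMarkers}(3). Its type differs from those of $v_-$ and $v_+$, so it lies between them on $\ell''$ by Lemma~\ref{LemMarkers}(2). By the claim, $v'\in B(\ell'')$. The letter of $B$ therefore consists of exactly the blocks $B(\ell')$, $\ell'\in S^-\times S^+$. Each of them is preceded by a block containing $v_-$ and followed by a block containing $v_+$, so this letter is regular.
\end{proof}

To avoid questions of measurability, use the Hahn--Banach theorem to fix a positive linear functional $\E$ on all bounded functions of $t\in[\tau,2\tau)$ which extends the normalized Lebesgue integral. Put $\bar\nu(S,t)=\max_{S'\subset S}\nu(S',t)$. For fixed $S$ this is a bounded function of $t$, and summing the tail bounds of Lemma~\ref{LemTail} gives
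\begin{equation}\label{EqMoments}
\E\bigl[\bar\nu(S,t)^j\bigr]\le A\qquad\text{for each } j\ge1 .
\end{equation}

\paragraph{Step 3: Filling cycles.}
Fix $S$ and $t$, and write $\nu=\nu(S,t)$. A \emph{subword} is a nonempty string $w=\alpha_0\cdots\alpha_r$ of letters which occurs consecutively in some $w(\ell)$. Let $W_k(S)$ be the vector space, with its $\ell^1$ norm, whose basis consists of the symbols
$$(w;i_0,\dots,i_k),\qquad w=\alpha_0\cdots\alpha_r\text{ a subword},\quad0=i_0<\dots<i_k=r.$$
The $j^{\text{th}}$ face is obtained by deleting $i_j$, and then trimming $w$ and renumbering if $j=0$ or $j=k$. This makes $W_*(S)$ a chain complex.

For a subword $w$, let $\Delta_*(w)$ be the simplicial chain complex of the full simplex on the positions $0,\dots,r$. Trimming gives a chain map $\Delta_*(w)\to W_*(S)$ of norm $\le1$. A family of operators on the complexes $\Delta_*(w)$ which commutes with inclusions of subwords induces an operator on $W_*(S)$. One example is the operator $\sub$ in degree $1$, which sends $(i,j)$ to $(i,i+1)+\dots+(j-1,j)$. It is idempotent, and $\bdy\circ\sub=\bdy$.

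\begin{lemma}\label{LemFill}
Let $z\in W_k(S)$. Suppose that either $k\ge2$ and $\bdy z=0$, or $k=1$ and $\sub z=0$. Then $z=\bdy z'$ for some $z'$ with $\|z'\|_1\le A\nu\|z\|_1$.
\end{lemma}

\begin{proof}
Given a subword $w$, cut the interval $[0,r]$ at the interior positions occupied by irregular letters. This produces at most $\nu$ closed intervals $J$. The closest point retraction onto $J$ induces a chain map $\pi_J$ of $\Delta_*(w)$, degenerate simplices being zero. Let $\Pi$ be the identity in degree $0$, and let $\Pi=\sum_J\pi_J$ in positive degrees. This is a chain map; in degree $1$ the verification is a telescoping sum. It has norm $\le\nu$, it commutes with inclusions of subwords, and $\sub\circ\,\Pi=\sub$.

Define $Q=0$ in degree $0$. For a simplex $\sigma$ of positive dimension, define $Q\sigma$ inductively to be the cone, from the first vertex of $\sigma$, over the cycle $\sigma-\Pi\sigma-Q\bdy\sigma$. Then $\bdy Q+Q\bdy=\mathrm{id}-\Pi$, the operator $Q$ commutes with inclusions of subwords, and it has norm $\le A\nu$ in each degree. So $\Pi$ and $Q$ act on $W_*(S)$. In both cases of the lemma $z$ is a cycle, and hence $z=\Pi z+\bdy Qz$. It remains to fill $\Pi z$.

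An \emph{arc} is a subword with at least two letters, whose first and last letters are irregular and whose other letters are regular. Every occurrence of a regular letter $\alpha$ is preceded by $\alpha_-$ and followed by $\alpha_+$. So a subword with at least two letters and no irregular interior letter extends to an arc in exactly one way. It follows that for $j\ge1$ the spaces $\Delta_j(w)$, as $w$ ranges over the arcs, embed in $W_j(S)$ with disjoint bases. Their sum contains the image of $\Pi$. Write $\Pi z=\sum_wz_w$ accordingly.

If $k\ge2$, each $z_w$ is a cycle of $\Delta_*(w)$, since $k-1\ge1$. If $k=1$, then $\sub\Pi z=0$ implies $\sub z_w=0$ for every $w$, so again $z_w$ is a cycle of $\Delta_*(w)$. Coning off each $z_w$ fills $\Pi z$ by a chain of norm at most $\|\Pi z\|_1\le\nu\|z\|_1$.
\end{proof}

\paragraph{Step 4: A cochain map from $F$ to $N$.}
If $S'\subset S$, each letter of $S'$ is contained in a letter of $S$. This gives chain maps $W_*(S')\to W_*(S)$ of norm $\le1$, which commute with $\sub$, are compatible with composition of inclusions, and are $N$-equivariant. We suppress them from the notation. For $\bar g=(g_0,\dots,g_k)\in N^{k+1}$, put $S(\bar g)=\{g_0o,\dots,g_ko\}$.

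For each $t$ we construct chains $\Phi_t(\bar g)\in W_k(S(\bar g))$, equivariantly in $\bar g$, such that
\begin{gather}
\bdy\Phi_t(\bar g)=\sum_j(-1)^j\Phi_t(\bdy_j\bar g),\label{EqChain}\\
\|\Phi_t(\bar g)\|_1\le A\,\bar\nu(S(\bar g),t)^k\qquad\text{if }k\ge2.\label{EqNorm}
\end{gather}
In degree $0$ put $\Phi_t=0$. Let $[\![x,y]\!]$ be the $1$-simplex spanning the whole word $w(x,y)$, or zero if that word has fewer than two letters. Writing $x_i=g_io$, put
$$\Phi_t(g_0,g_1)=\tfrac12(\mathrm{id}-\sub)\bigl([\![x_0,x_1]\!]-[\![x_1,x_0]\!]\bigr).$$
This is a cycle, as \eqref{EqChain} requires.

For $k\ge2$ it suffices to treat tuples with $g_0=1$, and then to extend equivariantly. Let $z$ be the right side of \eqref{EqChain}. If $k=2$ then $z=(\mathrm{id}-\sub)z_0$, where
$$z_0=\tfrac12\sum_{i\in\Z/3}\bigl([\![x_i,x_{i+1}]\!]-[\![x_{i+1},x_i]\!]\bigr).$$
For a regular letter $\alpha$ with partition $S^\pm$, the coefficient of the two-letter subword $\alpha\alpha_+$ in $\sub z_0$ is
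$$\tfrac12\sum_{i\in\Z/3}\bigl(\mathbf 1_{S^+}(x_{i+1})-\mathbf 1_{S^+}(x_i)\bigr)=0 .$$
The subwords beginning with irregular letters contribute at most $3\nu$ to the norm of $\sub z_0$. So $\|z\|_1\le6\nu$ and $\sub z=0$, and Lemma~\ref{LemFill} supplies $\Phi_t(\bar g)$. If $k\ge3$ then, by induction, $z$ is a cycle of degree $\ge2$ and norm $\le A\bar\nu^{k-1}$, and we apply Lemma~\ref{LemFill} again.

Next define $\lambda\colon\{1,\dots,6\}^2\to F$ by
$$\lambda(1,2)=a,\quad\lambda(2,1)=a^{-1},\quad\lambda(4,5)=b,\quad\lambda(5,4)=b^{-1},$$
and $\lambda=1$ on all other pairs. For a subword $\alpha_0\cdots\alpha_r$, put $f_0=1$ and $f_i=f_{i-1}\,\lambda(\text{type }\alpha_{i-1},\text{type }\alpha_i)$. Send $(w;i_0,\dots,i_k)$ to the $F$-orbit of $(f_{i_0},\dots,f_{i_k})$. This defines a chain map $\lambda_*$ of norm $\le1$ from $W_*(S)$ to the coinvariants $C_*(F)_F$. It is compatible with inclusions of finite sets and is invariant under~$N$.

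For any cochain $c$ on $F$, bounded or not, define a cochain on $N$ by
$$\Theta c\,(\bar g)=\E\bigl[c(\lambda_*\Phi_t(\bar g))\bigr].$$
For fixed $\bar g$, the lengths of the words involved and the norm of $\Phi_t(\bar g)$ are bounded independently of $t$. So only finitely many orbits occur, and the function being averaged is bounded. By \eqref{EqChain}, $\Theta$ commutes with coboundaries. By \eqref{EqNorm} and \eqref{EqMoments},
\begin{equation}\label{EqTheta}
\|\Theta c\|_\infty\le A\|c\|_\infty\qquad\text{in each degree }\ge2 .
\end{equation}

\paragraph{Step 5: A free subgroup on which $\Theta$ changes nothing.}
For $M\ge\max\{M_0,L\}$ define $\phi\colon F\to N$ by
$$\phi(a)=u_1^Mu_2^Mu_3^M,\qquad\phi(b)=u_4^Mu_5^Mu_6^M .$$

\begin{lemma}\label{LemRestrict}
If $M$ is large enough then $\phi$ is injective, and for every $\kappa$ and every bounded cocycle $c$ on $F$ of degree $\ge2$, the cocycles $(i_\kappa\circ\phi)^*\Theta c$ and $c$ represent the same bounded cohomology class.
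\end{lemma}

\begin{proof}
Fix $\kappa$. Divide each edge $[f,fa]$ of $T$ into three \emph{thirds}, of types $1,2,3$ in this order, and each edge $[f,fb]$ into thirds of types $4,5,6$. Adjacent thirds have different types. Subdivide each third into $M$ steps. Reading the letter $i_\kappa(u_j)$ along each step of type $j$ defines an equivariant map $\zeta$ from the vertices of the subdivided tree to $X$, with $\zeta(f)=i_\kappa\phi(f)o$ for $f\in F$. The Syllable Property applies to the image of each path $[f,f']$. In particular $\zeta$ is injective on $F$ for large $M$, and so is $\phi$.

\emph{The blocks of a line.} Let $\ell=(\zeta(f),\zeta(f'))$ with $f\ne f'$, and let $e_1,\dots,e_r$ be the thirds crossed by $[f,f']$. Their endpoints give segments which are $C_0$-aligned with $\ell$. The shadows are intervals $[H_{i-1},H_i]$, each of length $>2O$, which tile $[0,d(\zeta(f),\zeta(f'))]$.

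Let $v$ be active for $\ell$. Its shadow has length $>2O$, and meets each tile of a different type in length at most $O$. So it contains no tile of a different type, and is not covered by such tiles. It therefore overlaps a tile $[H_{i-1},H_i]$ of its own type, and is contained in $[H_{i-1}-O,H_i+O]$. Hence the height of $v$ lies in $[H_{i-1}-O,H_i-O)$. Conversely, the first $L$ steps of $e_i$ give a $C_0$-aligned marker of height $H_{i-1}$, which is active.

It follows that $\ell$ has exactly $r$ blocks, the $i^{\text{th}}$ having the type of $e_i$. Moreover, by the Morse lemma, the initial point of each marker in the $i^{\text{th}}$ block is within a distance $A_1$ of $\zeta(e_i)$, where $A_1$ is independent of $M$. Distinct unoriented thirds of the same type are at least $M$ steps apart. Choose $M$ so that $M/C_0-C_0>2A_1$. Then two blocks with a marker in common correspond to the same unoriented third. Thus, for finite $S\subset\zeta(F)$, each letter of $S$ determines a third. This assignment is equivariant and compatible with inclusions.

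\emph{Lifting $\lambda_*$.} Define $\mu(e)\in F$ for each third $e$ by sending the thirds of types $1,2,3$ of $[f,fa]$ to $f,fa,fa$, and the thirds of types $4,5,6$ of $[f,fb]$ to $f,fb,fb$. For adjacent thirds we have
$$\mu(e)^{-1}\mu(e')=\lambda(\text{type }e,\text{type }e').$$
So applying $\mu$ to the vertices of a simplex gives a chain map $\mu_*\colon W_*(S)\to C_*(F)$ which lifts $\lambda_*$. Put
$$\Psi_t(\bar f)=\mu_*\Phi_t(i_\kappa\phi(\bar f)).$$
Then $\Psi_t$ is an $F$-equivariant chain map from $C_*(F)$ to itself, and $(i_\kappa\circ\phi)^*\Theta c=\E[c\circ\Psi_t]$. In degree $1$,
$$\Psi_t(f,f')=\tfrac12\bigl((f,f')-(f',f)\bigr)-\tfrac12\sum\bigl((e^-,e^+)-(e^+,e^-)\bigr),$$
where the sum runs over the oriented edges $(e^-,e^+)$ of the path $[f,f']$. Since $T$ is a tree, this sum vanishes on the boundary of every $2$-simplex. We may therefore delete it, and redefine $\Psi_t$ to be the identity in degree $0$. The result is an equivariant chain map $\Psi'_t$ which agrees with $\Psi_t$ in degrees $\ge2$ and has norm $\le1$ in degrees $0$ and $1$.

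Put $Q_t=0$ in degree $0$, and inductively let $Q_t(\bar f)$ be the cone from $f_0$ over the cycle $\Psi'_t\bar f-\bar f-Q_t\bdy\bar f$. Then $Q_t$ is equivariant and $\bdy Q_t+Q_t\bdy=\Psi'_t-\mathrm{id}$. By \eqref{EqNorm}, in degree $k$ we have $\|Q_t(\bar f)\|_1\le A\,\bar\nu(S(i_\kappa\phi(\bar f)),t)^k$. So by \eqref{EqMoments}, $\E[c\circ Q_t]$ is a bounded cochain. Its coboundary is $\E[c\circ\Psi_t]-c$.
\end{proof}

\paragraph{Step 6: The proof of the Extension Theorem.}
It remains to pass from $N$ to $\Gamma$, for which we use the transfer. Define $r\colon\Gamma\to N$ by $r(w\gamma_\kappa)=w$ for $w\in N$. For a cochain $c$ on $N$, put
$$\tr c\,(g_0,\dots,g_n)=\frac1K\sum_{\kappa=1}^Kc\bigl(r(\gamma_\kappa g_0),\dots,r(\gamma_\kappa g_n)\bigr).$$
This function is $\Gamma$-invariant, because $r$ is $N$-equivariant and right multiplication permutes the cosets $N\gamma_\kappa$. The map $\tr$ commutes with coboundaries and does not increase norms, and the restriction of $\tr c$ to $N$ is $\frac1K\sum_\kappa i_\kappa^*c$.

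By Lemma~\ref{LemRestrict}, for every bounded cocycle $c$ on $F$ of degree $n\ge2$ we have
$$\phi^*[\tr\Theta c]=\frac1K\sum_{\kappa=1}^K\bigl[(i_\kappa\circ\phi)^*\Theta c\bigr]=[c].$$
The class $[\tr\Theta c]$ is exact, because $[c]$ is exact and $\tr\circ\,\Theta$ is defined on unbounded cochains too. For $n\ge3$, inequality \eqref{EqTheta} in degrees $n-1$ and $n$ shows that $[c]\mapsto[\tr\Theta c]$ is well defined, linear and bounded.

For $n=2$ we first select representatives. Each class of $H^2_b(F;\R)$ is represented by the coboundary of a unique homogeneous quasimorphism vanishing on $a$ and $b$. This representative depends linearly on the class, and its norm is at most twice the seminorm of the class \cite[Lemma 2.58]{Calegari}. Applying $\tr\circ\,\Theta$ to it gives the required right inverse. \qed

\begin{proof}[Proof of the Main Theorem]
Let $E\colon H^n_b(F;\R)\to H^n_b(\Gamma;\R)$ be the right inverse given by the Extension Theorem. It is injective, and since $\phi^*$ does not increase seminorms, $\|\alpha\|\le\|E\alpha\|\le A\|\alpha\|$ for all $\alpha$. The assertion about classes of seminorm zero thus follows from the Free Group Theorem.

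Choose a map $j$ from the positive integers to themselves which takes every value infinitely often. For $\xi\in\ell^\infty$ we have $\limsup_m|\xi_{j(m)}|=\|\xi\|_\infty$. By the Free Group Theorem, $\xi\mapsto E[c_{\xi\circ j}]$ is a bi-Lipschitz linear embedding of $\ell^\infty$ into the exact classes of $H^n_b(\Gamma;\R)$.
\end{proof}

\end{document}
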